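\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\VV}{\mathbb V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\OS}{\mathcal O_{K,S}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fq}{\mathfrak q}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}

\begin{document}

\title{The Shafarevich conjecture for varieties with a generically finite period map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Shafarevich conjecture for the bases of smooth projective families with generically finite period map. Over a number field, among families with given Hilbert polynomials and good reduction outside a finite set of primes, only finitely many birational classes of bases occur, and only finitely many isomorphism classes of canonically polarized ones. There is no condition on the dimension, the weight, the Hodge numbers or the monodromy group. We apply the $p$-adic period method of \cite{LV} to the cohomology of the base with coefficients in high symmetric powers of a variation of Hodge structure. The monodromy of this cohomology is never computed. Instead, we show that a dense set of integral points would force it to be small, and we rule out small monodromy by studying the curvature of a Hodge bundle as the symmetric power grows.
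\end{abstract}

\maketitle

\section{Introduction}

Let $K\subseteq\C$ be a number field and $S$ a finite set of its primes. By a \emph{family} we mean a smooth, geometrically connected closed subvariety $X\subseteq\mathbb P^N_K$, together with a closed subscheme $Y\subseteq X\times\mathbb P^N$ for which $\pi\colon Y\to X$ is smooth. The family has \emph{good reduction outside $S$} if $X$ and $Y$ extend to closed subschemes $\cX$ and $\cY$ over $\OS$, with $\cX$ smooth over $\OS$ and $\cY$ smooth over $\cX$. Its period map is \emph{generically finite} if the period map of $\bigoplus_iR^i\pi_*\Q$ is an immersion at some point of $X(\C)$.

\begin{thm}[Theorem \ref{main}]\label{intro-main}
Fix $N$ and the Hilbert polynomials of $X$ and $Y$. Consider all families $Y\to X$ with good reduction outside $S$ and generically finite period map.

Their bases $X$ lie in finitely many birational classes over $\overline K$. The bases for which the canonical bundle of $\cX$ is relatively ample lie in finitely many isomorphism classes over $K$.
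\end{thm}

The hypothesis on the period map holds whenever the fibers satisfy infinitesimal Torelli and vary maximally in moduli. So the theorem applies, for instance, to the bases of maximally varying families of Calabi--Yau manifolds of any dimension. The conclusion concerns $X$ only. Finiteness of the total spaces $Y$ would contain the Shafarevich conjecture for arbitrary varieties, since one can multiply the fibers by a constant factor.

\medskip

Faltings \cite{Faltings} proved that only finitely many curves of given genus $g\geq2$, or abelian varieties of given dimension, have good reduction outside $S$. The same finiteness is expected for canonically polarized varieties; see \cite{JL} for its relation to the Lang--Vojta conjecture. Most known cases, such as those in \cite{Andre96} and \cite{JL}, are deduced from Faltings's theorem by attaching an abelian variety to the Hodge structure of $X$.

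Lawrence and Venkatesh \cite{LV} found a $p$-adic method that applies to Hodge structures of higher weight. It proves that integral points are not Zariski dense, so to obtain finiteness one must apply it to every subvariety of a moduli space. Lawrence and Sawin \cite{LS} achieved this for hypersurfaces in abelian varieties, and Kr\"amer and Maculan \cite{KM} for a large class of very irregular varieties. Both twist the cohomology of $X$ by characters coming from an abelian variety, and both depend on big monodromy theorems proved by sheaf convolution \cite{LS,JKLM}.

We also use twisted coefficients. But a variation of Hodge structure of higher weight supplies neither a map to an abelian variety nor an abelian scheme, and we have no big monodromy theorem. We replace it with a criterion that makes no assumption on the monodromy group. The \emph{level} of a simple factor $\fa$ of the complex monodromy Lie algebra is the largest $j$ for which $\fa$ has a nonzero component of Hodge type $(j,-j)$.

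\begin{thm}[Theorem \ref{level}]\label{intro-level}
Suppose that a smooth $\Q$-variety $Z$ of dimension $d$ has a Zariski dense set of $S$-integral points. Then every simple factor $\fa$ of the monodromy of a smooth projective family over $Z$ has level at most
\[81(d+3)(1+\log_2\dim\fa)^2.\]
\end{thm}

\subsection{Outline of the proof}

By Weil restriction we may work over $\Q$, as in \cite{LS}. We then have families $Y_z\to X_z$ parametrized by a variety $Z$ with dense integral points, and we must show that the $X_z$ are birational to one another.

A tensor construction gives a variation $\VV$ on the total space of the $X_z$ whose top Hodge bundle is a line bundle $L$, big on each $X_z$. We study the variations on $Z$ with fibers
\[H^n(X_z,\Sym^k\VV),\qquad n=\dim X_z,\]
as $k\to\infty$. Their ranks grow polynomially, so by Theorem \ref{intro-level} their simple factors have level $O(\log^2k)$. Deligne's finiteness theorem shows that only finitely many factors of any given dimension occur, over all $k$. It follows that, up to an error $o(k)$, the curvature of the top Hodge bundle $H^0(X_z,K_{X_z}\otimes L^k)$ comes from one fixed Lie algebra. Hence it satisfies, up to the same error, a linear differential equation independent of $k$.

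In the limit, this curvature becomes a function $c$ on the total space, which measures how fast the period image of $X_z$ moves. The function $c$ inherits the differential equation. Analytic continuation around loops in $X_z$ shows that no such equation can hold unless $c=0$. Thus all the $X_z$ are generically finite over one variety. A local computation, using the same bounds on curvature, shows that the branch divisor cannot move either.

\subsection{Outline of the paper}

Section \ref{sec:factors} proves the finiteness of factors of bounded dimension, and Section \ref{sec:level} proves Theorem \ref{intro-level}. Section \ref{sec:curv} turns these two results into estimates for curvature. Sections \ref{sec:image} and \ref{sec:branch} treat the period image and the branch divisor. The main theorem follows in Section \ref{sec:main}.

\section{Simple factors of monodromy}\label{sec:factors}

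Let $\HH$ be a finite direct sum of polarizable integral variations of Hodge structure on a smooth connected complex variety. Its flat connection is $D+\theta+\theta^*$, where $D$ is the Chern connection of the Hodge bundles and $\theta$ is the Higgs field. After a finite \'etale base change, the Zariski closure $G$ of monodromy is connected. Then $G$ is semisimple, its Lie algebra $\fg$ is a subvariation of $\End\HH$, and $\theta$ and $\theta^*$ take values in $\fg_\C$ \cite{HodgeII,Andre92}.

We call the simple ideals of $\fg_\C$ the \emph{factors} of $\HH$. A factor $\fa$ is an irreducible local system of Lie algebras. Its Hodge grading $\fa=\bigoplus\fa^j$ is given by the adjoint action of an element $\mu\in\fa$, and its level is the largest $j$ with $\fa^j\ne0$. An irreducible local system underlies at most one polarizable complex variation, up to shift \cite[1.13]{Deligne87}. So the grading, Higgs field and Chern connection of $\fa$ depend only on the local system $\fa$.

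The following lemma is known; compare \cite{BKU}.

\begin{lem}\label{string}
If the simple roots of $\fa$ are chosen so that $\mu$ is dominant, then each of them takes the value $0$ or $1$ on $\mu$. Consequently, consecutive eigenvalues of $\mu$ on an irreducible representation of $\fa$ differ by $1$.
\end{lem}

\begin{proof}
The subalgebra generated by $\fa^{-1}$, $\fa^0$ and $\fa^1$ is preserved by $D$, $\theta$ and $\theta^*$. It is therefore flat, so it is all of $\fa$. A simple root with value at least $2$ occurs in no root of these three spaces, so there is no such simple root.
\end{proof}

For the rest of this section, let $Z$ be a smooth quasi-projective scheme over $\Z[1/m]$ with $Z_\C$ connected, and let
\begin{equation}\label{tower}
\cY\xrightarrow{\ \pi\ }\cX\xrightarrow{\ f\ }Z
\end{equation}
be smooth projective morphisms. Let $\cY^a$ be the $a$-fold fiber power of $\cY$ over $\cX$. Let $\HH_a$ be the local system on $Z_\C$ formed by the total cohomology of the fibers of $\cY^a\to Z$.

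\begin{lem}\label{finite}
There is a finite \'etale cover of $Z_\C$ on which every $\HH_a$ has connected monodromy group. On this cover, for each $\delta$, the factors of dimension at most $\delta$ of all the $\HH_a$ lie in finitely many isomorphism classes.
\end{lem}

\begin{proof}
We may assume $15\mid m$. Let $\ell\in\{3,5\}$. On each component of $\cX$, the sheaf $\bigoplus_iR^i\pi_*\mathbb F_\ell$ has finite monodromy group. The simple modules of these groups give finitely many lisse sheaves $\mathcal F$ on $\cX$. Choose a finite Galois \'etale cover $Z_1\to Z$ trivializing all the sheaves $R^if_*\mathcal F$, for both values of $\ell$.

By the K\"unneth formula, the mod $\ell$ cohomology sheaves of $\cY^a\to\cX$ are iterated extensions of the sheaves $\mathcal F$. By the Leray spectral sequence, $\pi_1(Z_1)$ acts unipotently on the mod $\ell$ cohomology of the fibers of $\cY^a\to Z$. So it acts on $\HH_a\otimes\Q_\ell$ through a pro-$\ell$ group. The component group of the geometric monodromy is then both a $3$-group and a $5$-group, and is trivial.

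Fix a point $y\in Z_1(\mathbb F_q)$, in a characteristic greater than $5$ where $Z_1$ has a smooth compactification with relative normal crossings boundary. The eigenvalues of Frobenius at $y$ on $\HH_a$ are algebraic integers independent of $\ell$. They are congruent to $1$ modulo every prime above $3$ or $5$, so the group they generate is torsion-free. Hence Frobenius generates a Zariski dense subgroup of a connected algebraic group. Since it normalizes the geometric monodromy group, it preserves each factor.

Fix an isomorphism $\C\cong\overline\Q_3$. Specialization identifies the geometric pro-$3$ fundamental groups in the two characteristics. We have shown that each factor descends to a tame, geometrically irreducible lisse sheaf on the component of $Z_{1,\mathbb F_q}$ containing $y$. By Deligne's theorem \cite[Theorem 1.1]{EK}, there are only finitely many such sheaves of bounded rank, up to twist by characters of the Galois group of $\mathbb F_q$. Finally, an isomorphism between the local systems underlying two factors identifies their monodromy Lie algebras, which are the factors themselves.
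\end{proof}

\section{Integral points and the level of a factor}\label{sec:level}

The goal of this section is the following theorem.

\begin{thm}\label{level}
Let $Z$ be smooth over $\Z[1/m]$, with $Z_\C$ connected of dimension $d$, and suppose that $Z(\Z[1/m])$ is Zariski dense. Let $\HH$ be the cohomology, in some degree, of a smooth projective scheme over $Z$. Then every factor $\fa$ of $\HH$ has level at most $81(d+3)(1+\log_2\dim\fa)^2$.
\end{thm}

As in \cite{LV}, the main difficulty is that the Galois representations at integral points are not known to be semisimple. In addition, the centralizer of Frobenius may be large. We deal with the second difficulty by projecting to a subalgebra on which that centralizer acts through a small group.

\begin{lem}\label{subalgebra}
Let $\fa$ be $\mathfrak{sl}(E)$, $\mathfrak{sp}(E)$ or $\mathfrak{so}(E)$, with $\dim E\geq7$, and let $A$ be its adjoint group. Let $T\subseteq A$ be a torus, and let $\mu$ be a cocharacter of $T$ of level $w$ satisfying the conclusion of Lemma \ref{string}.

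Then there are a self-dual subrepresentation $\fq\subseteq\fa$ of the normalizer $N_A(T)$, and integers $t\geq1$ and $r\geq w/(1+\log_2\dim E)$, with the following properties.
\begin{enumerate}
\item The centralizer $Z_A(T)$ acts on $\fq$ through a group of dimension at most $2t$.
\item The sum $s$ of the positive eigenvalues of $\mu$ on $\fq$ satisfies
\[s\geq t\Big(\frac{r^2-1}{16}-\frac w2\Big).\]
\end{enumerate}
\end{lem}

\begin{proof}
Decompose $E$ into weight spaces $E_\chi$ for $\Lie T$. For $b$ a power of $2$, let $E(b)$ be the sum of those with $b\leq\dim E_\chi<2b$. The element $\mu$ has at least $w+1$ eigenvalues on $E$. So for some $b$ it has $r\geq w/(1+\log_2\dim E)$ distinct eigenvalues on $E(b)$.

Put $a=\dim E(b)$ and $t=ab$. In the symplectic and orthogonal cases $E(b)$ is nondegenerate. Let $\fq$ be $\mathfrak{sl}$, $\mathfrak{sp}$ or $\mathfrak{so}$ of $E(b)$, respectively. It is stable under $N_A(T)$, and (1) holds because $\sum(\dim E_\chi)^2\leq2ab$, the sum being over the weights of $E(b)$.

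Let $\mu_1,\dots,\mu_a$ be the eigenvalues of $\mu$ on $E(b)$. Their differences are integers, and each of the $r$ values occurs at least $b$ times. Therefore
\[\sum_{i,j}|\mu_i-\mu_j|\geq ab\,\frac{r^2-1}4.\]
In the linear case the left side is $2s$. In the other cases the eigenvalues are symmetric about zero, and $\fq$ is $\Sym^2E(b)$ or $\wedge^2E(b)$. Then
\[2s\geq\frac12\sum_{i,j}|\mu_i+\mu_j|-\sum_i|\mu_i|\geq ab\,\frac{r^2-1}8-aw.\qedhere\]
\end{proof}

We use the following four results. For an integral point $x$, write $\rho_{x,\ell}$ for the representation of $\operatorname{Gal}_\Q$ on $\HH_x\otimes\Q_\ell$.

\begin{enumerate}
\item[(a)] (Faltings; see \cite[Lemma 2.3]{LV}.) For fixed $\ell$, the semisimplifications $\rho_{x,\ell}^{ss}$ lie in finitely many isomorphism classes.
\item[(b)] (Serre \cite{SerreRibet}.) The rank of the Zariski closure of the image of $\rho_{x,\ell}$ is independent of $\ell$. For infinitely many $p$, the Frobenius eigenvalues at $p$ generate a multiplicative group of this rank.
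\item[(c)] (\cite[Chapters II, III]{SerreAbelian}.) Let $F/\Q$ be finite Galois, and let $\psi$ be a $p$-adic character of $\operatorname{Gal}_F$ that is Hodge--Tate and pure of weight zero. Then $\psi$ comes from an algebraic Hecke character of weight zero. Hence, if $\iota$ is any complex conjugation, $\psi$ and its conjugate by $\iota$ have opposite Hodge--Tate weights at each embedding $F\to\overline\Q_p$.
\item[(d)] (\cite[Lemma 6.1, Theorem 6.4]{LS}, extending \cite[\S9]{LV} and based on \cite{BT}.) On a residue disk in $Z(\Z_p)$, the $p$-adic period map takes values in a flag variety of the differential Galois group of $\HH$. The preimage of a closed subvariety of codimension at least $d$ is not Zariski dense in $Z$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{level}]
By the Chevalley--Weil theorem, the integral points lift to finitely many twists of any given finite Galois \'etale cover, after enlarging $m$. So we may assume that the monodromy group $G$ is connected.

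Suppose that $\fa$ violates the bound. Among the factors of the same dimension, take $\fa$ to have the largest level $w$. By Lemma \ref{string}, $w$ is less than the Coxeter number. So $\fa$ is classical, with a standard representation $E$ satisfying $7\leq\dim E\leq\dim\fa$.

\smallskip
\emph{Step 1: choice of the prime.}
By (a), there is a Zariski dense set $\Sigma$ of integral points with the same $\rho_{x,\ell}^{ss}$. Frobenius polynomials are independent of $\ell$, so these points have the same $\rho_{x,p}^{ss}$ for every $p$. Choose $p\nmid m\ell$ as in (b), and replace $\Sigma$ with a dense subset lying in one residue disk.

The Gauss--Manin connection identifies all the spaces $D_{cris}(\rho_{x,p})$, for $x\in\Sigma$, with one vector space $V$ carrying a Frobenius $\varphi$. Let $F_x$ be the Hodge filtration on $V$. We extend scalars to $\overline\Q_p$, and regard $G$, in its de Rham form, as a subgroup of $GL(V)$.

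On the Tannakian category generated by the global representation $\rho_{x,p}$, the functor $D_{cris}$ is a fiber functor. Let $H_x\subseteq GL(V)$ be its automorphism group. This group contains $\varphi$, and $F_x$ is split by one of its cocharacters. It also normalizes $G$. Indeed, $G$ is the pointwise stabilizer of the spaces of monodromy-invariant tensors. By the global invariant cycle theorem \cite[4.1.1]{HodgeII}, these spaces are images of the cohomology of smooth projective $\Q$-varieties, so $H_x$ preserves them.

Let $T$ be the identity component of the Zariski closure of the group generated by the semisimple part of $\varphi$. By \cite{KatzMessing}, the eigenvalues of $\varphi$ are the Frobenius eigenvalues at $p$. By our choice of $p$, the torus $T$ is therefore a maximal torus of every $H_x$.

\smallskip
\emph{Step 2: the position of the Hodge filtration.}
Write $H_x^0=U_x\rtimes R_x$, where $U_x$ is the unipotent radical and $T\subseteq R_x$. The quotient $H_x/U_x$ is the Tannakian group of $\rho_{x,p}^{ss}$. So we may identify all the $R_x$ with one group $R\supseteq T$, in such a way that the filtration $F_R$ induced by $F_x$ on representations of $R$ is independent of $x$.

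For a cocharacter $\mu$, let $F_\mu$ be the filtration it defines. We use subscripts such as $\mu<0$ for sums of weight spaces. The Weyl translates of the open cell cover a flag variety, so
\[F_R=\exp(\xi)F_\mu\]
for some cocharacter $\mu$ of $T$ and some $\xi\in(\Lie R)_{\mu<0}$. Then $F_x\in U_x\exp(\xi)F_\mu$. The unipotent group $U_x\exp((\Lie R)_{\mu<0})$ is the product of its subgroups of negative and of nonnegative weights, and the second subgroup lies in $U_x$ and fixes $F_\mu$. Hence
\begin{equation}\label{position}
F_x\in\exp\big(\xi+(\Lie U_x)_{\mu<0}\big)F_\mu.
\end{equation}

Let $A$ be the adjoint group of $\fa$. Conjugation gives a homomorphism $j_x\colon H_x^0\to A$, whose restriction to $T$ is independent of $x$. Let $C$ be the centralizer of $j_x(T)$ in $A$. By the Borel--Tits theorem, there is a cocharacter $\nu$ of $A$ that commutes with $j_x(R)$ and satisfies $\Lie j_x(U_x)\subseteq\fa_{\nu>0}$. By \eqref{position}, the filtration induced by $F_x$ on $\fa$ lies in the closure $W$ of
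\begin{equation}\label{W}
\exp\Big(\operatorname{Ad}(C)\big(j_x(\xi)+\fa_{\mu<0,\ \nu>0}\big)\Big)F_\mu
\end{equation}
in the flag variety of $A$. Note that $C$ acts linearly on the open cell $\fa_{\mu<0}$.

Only finitely many sets $W$ arise as $x$ and $\nu$ vary. Indeed, the character of $R$ on $\fa$ is fixed, so the homomorphisms $j_x|_R$ lie in finitely many $A$-conjugacy classes \cite{Richardson}. They agree on $T$, so they lie in finitely many $C$-conjugacy classes. Given $j_x|_R$, its centralizer lies in $C$, and we may conjugate $\nu$ into a fixed maximal torus of that centralizer. This leaves finitely many possibilities for $\fa_{\nu>0}$. The same discussion applies to every other factor.

\smallskip
\emph{Step 3: complex conjugation.}
Fix $x$. An isomorphism of fiber functors gives a homomorphism $\operatorname{Gal}_\Q\to H_x(\overline\Q_p)$. Multiplying the image of a complex conjugation by an element of $H_x^0$, we obtain an element $\iota$ that normalizes $R_x$ and $T$. Take $\fq,t,r,s$ from Lemma \ref{subalgebra}, applied to $j_x(T)$ and $\mu$. Let $(\fa',\fq',\nu')$ be the conjugate of $(\fa,\fq,\nu)$ by $\iota$. Then $\fa'$ is a factor of level at most $w$, and $\nu'$ defines a set $W'$ as in \eqref{W}, containing the filtration induced by $F_x$ on $\fa'$. Put
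\[e=\dim\fq_{\mu<0,\ \nu\leq0},\qquad e'=\dim\fq'_{\mu<0,\ \nu'\leq0}.\]
Projecting \eqref{W} to $\fq_{\mu<0}$ along a $C$-stable complement, and likewise for $\fa'$, we find
\begin{equation}\label{codim}
\operatorname{codim}W\geq e-2t,\qquad\operatorname{codim}W'\geq e'-2t.
\end{equation}

Let $\psi$ and $\psi'$ be the characters of $T$ on $\det\fq_{\nu>0}$ and $\det\fq'_{\nu'>0}$. They are conjugate under $\iota$. They are invariant under the Weyl group of $R$, so positive powers of them extend to characters of $H_x^0$. The resulting characters of an open subgroup of $\operatorname{Gal}_\Q$ are Hodge--Tate. They are pure of weight zero, because $\psi$ and $\psi'$ are sums of weights of $\End V$. So (c) gives
\[\langle\psi,\mu\rangle+\langle\psi',\mu\rangle=0.\]

Now $\langle\psi,\mu\rangle$ is the trace of $\mu$ on $\fq_{\nu>0}$. By self-duality, at most $e$ of the eigenvalues on this space are positive, and each is at most $w$. The negative ones have sum at most $-s+ew$. Thus $\langle\psi,\mu\rangle\leq2ew-s$. In the same way $\langle\psi',\mu\rangle\leq2e'w$. It follows that $\max(e,e')\geq s/(4w)$.

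Since $\fa$ violates the bound, we have $r^2>81(d+3)w$. By \eqref{codim}, one of $W$ and $W'$ has codimension at least
\[t\Big(\frac{r^2-1}{64w}-3\Big)\geq d.\]
The flag variety of $G$ is the product of those of its factors. So the points $F_x$, for $x\in\Sigma$, lie in a finite union of subvarieties of codimension at least $d$. This contradicts (d).
\end{proof}

\section{The curvature of high symmetric powers}\label{sec:curv}

On a disk with coordinate $z$, we write $\theta$ and $D$ for the Higgs field and the Chern connection evaluated on $\partial/\partial z$. The curvature of the Hodge bundles is $\Theta=\theta^*\theta-\theta\theta^*$. Norms of endomorphisms are operator norms unless we say otherwise. We begin with two estimates that are uniform in the rank. The first is a form of the Ahlfors--Schwarz lemma.

\begin{lem}\label{schwarz}
Consider a polarized complex variation on the unit disk, with Hodge bundles $E_0,\dots,E_l$. On any compact subset,
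\[\|D^j\Theta\|\leq C_j(l+1)^{j+2},\]
where $C_j$ depends only on $j$ and the subset.
\end{lem}

\begin{proof}
Shrinking the disk slightly, we may assume that the variation extends across the boundary. Write $\theta_i\colon E_{i-1}\to E_i$ and $a_i=i(l+1-i)$, for $1\leq i\leq l$. Suppose that the maximum $M$ of $\|\theta_i\|^2(1-|z|^2)^2/a_i$ is positive and is attained at $(i,z_0)$.

Choose a unit vector $u\in E_{i-1}$ and a unit functional $\lambda$ on $E_i$ with $\lambda(\theta u)=\|\theta_i\|$ at $z_0$. Extend them holomorphically, with vanishing covariant derivatives at $z_0$. The function $\log\big(|\lambda(\theta u)|^2/(|\lambda|^2|u|^2)\big)$ is at most $\log\|\theta_i\|^2$, with equality at $z_0$. Applying $\partial_z\partial_{\bar z}$ and using the formula for $\Theta$, we get
\[\frac2{(1-|z_0|^2)^2}\geq2\|\theta_i\|^2-\|\theta_{i-1}\|^2-\|\theta_{i+1}\|^2\geq\frac{2M}{(1-|z_0|^2)^2}.\]
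So $M\leq1$, and $\|\theta\|\leq C(l+1)$ on compact subsets.

Now rescale a disk of radius comparable to $1/(l+1)$ to unit size. Let $h$ be the matrix of the Hodge metric in a flat frame that is orthonormal at the center. Since $\theta=-\frac12h^{-1}\partial_zh$, the matrices $h$, $h^{-1}$ and $dh$ have bounded norm. The harmonic map equation reads
\[2\,\partial_z\partial_{\bar z}h=\partial_zh\,h^{-1}\partial_{\bar z}h+\partial_{\bar z}h\,h^{-1}\partial_zh.\]
Apply interior estimates for the Laplacian repeatedly to the functions $\langle hu,u'\rangle$, for constant unit vectors $u,u'$. This bounds every derivative of $h$ in operator norm, independently of the rank. Undoing the rescaling gives the result.
\end{proof}

\begin{lem}\label{repnorm}
For every $\epsilon>0$ there are constants $\delta$ and $C$ with the following property. Let $\fa$ be a simple Lie algebra of dimension greater than $\delta$, and $V$ an irreducible representation. Give $\fa$ and $V$ metrics invariant under a compact form of $\fa$. Then
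\[\|A\|_V\leq C(\dim V)^\epsilon\,\|\operatorname{ad}A\|\qquad\text{for all }A\in\fa.\]
\end{lem}

\begin{proof}
Fix an integer $r>1/\epsilon$. For large $\delta$, the algebra $\fa$ is classical of rank at least $r$. We may assume that $A$ is self-adjoint and that $\|\operatorname{ad}A\|=1$. Then $A$ has norm at most $1$ on the standard representation $E$.

Each fundamental representation lies in $\wedge^jE$ or its dual, with $j\leq\frac12\dim E$, or else is a spin representation, in which case we let $j$ be the rank. It has dimension at least $2^{j-1}$, and $A$ has norm at most $j$ on it. So the highest weight of $V$ involves only $O(\log\dim V)$ fundamental weights, each with $j=O(\log\dim V)$.

Suppose one of them has coefficient $b$. The corresponding flag variety has dimension at least $r$, so $\dim V\geq\binom{b+r}r$ by the Borel--Weil theorem. Thus $b\leq r(\dim V)^{1/r}$. The lemma follows by embedding $V$ in the corresponding tensor product of fundamental representations.
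\end{proof}

\subsection*{Standing assumptions}
From here through Section \ref{sec:branch}, we take morphisms \eqref{tower} and assume that $Z(\Z[1/m])$ is Zariski dense. We then work over $\C$, and write $f\colon\cX\to Z$ for one connected component of $\cX_\C$. We assume that its fibers $X_z$ are connected of dimension $n\geq1$, and that the period map of $\mathbb W=\bigoplus_iR^i\pi_*\Q$ is generically finite on some fiber.

The monodromy Lie algebras of the restrictions $\mathbb W|_{X_z}$ form a subvariation $\fh\subseteq\End\mathbb W$ on $\cX$. The Higgs field of $\mathbb W$ along a fiber lies in $\fh_\C$. So on each fiber the period maps of $\fh$ and $\mathbb W$ have the same rank. Put
\[\VV=\bigotimes_{j\geq1}\wedge^{\operatorname{rk}F^j\fh}\,\fh,\qquad L=\bigotimes_{j\geq1}\det F^j\fh.\]
The line bundle $L$ is the top Hodge bundle of $\VV$. Its curvature form $\omega$ is semipositive, and its kernel is the kernel of the differential of the period map of $\fh$ \cite{Griffiths}. The integral of $\omega^n$ over $X_z$ is independent of $z$, so it is positive for all $z$.

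Consider the variation $R^nf_*\Sym^k\VV$ on $Z$. Its top Hodge bundle is
\[E_k=f_*(K_{\cX/Z}\otimes L^k),\]
with the $L^2$ metric; see \cite[\S2]{Zucker}. Let $\Theta_k$ be the curvature of $E_k$ along a holomorphic disk $\Delta$ in $Z$.

\begin{prop}\label{ode}
For each $j\geq0$, the operators $k^{-1}D^j\Theta_k$ are bounded on compact subsets of $\Delta$, uniformly in $k$. Moreover, on some smaller disk there are smooth functions $a_0,\dots,a_J$, with $a_J=1$, such that
\[k^{-1}\sum_{j=0}^Ja_jD^j\Theta_k\longrightarrow0\]
uniformly as $k\to\infty$.
\end{prop}

\begin{proof}
For some fixed $a$, the local system $\VV$ is a summand of $\mathbb W^{\otimes a}$. By degeneration of the Leray spectral sequence and semisimplicity, $R^nf_*\Sym^k\VV$ is a summand of $\HH_{ak}$. It has rank $k^{O(1)}$, and its Hodge types lie in an interval of length $O(k)$. By Theorem \ref{level}, its factors have level $O(\log^2k)$.

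Lift $\Delta$ to the cover of Lemma \ref{finite}. The operator $D^j\Theta_k$ is the restriction to $E_k$ of the action of $\sum_\fa D^j\Theta_\fa$, where $\fa$ runs over the factors and $\Theta_\fa\in\fa$ depends only on $\fa$. By Lemma \ref{schwarz},
\[\|\operatorname{ad}D^j\Theta_\fa\|=O\big((\log k)^{2j+4}\big).\]
An irreducible summand of $R^nf_*\Sym^k\VV_\C$ is a tensor product of representations of $O(\log k)$ factors. So by Lemma \ref{repnorm} we can choose $\delta$ such that, for every $j$, the factors of dimension greater than $\delta$ contribute $O(k^{1/2})$ to $D^j\Theta_k$.

By Lemma \ref{finite}, the remaining factors come from a finite list independent of $k$. Those of level zero have $\Theta_\fa=0$. For the others, $\mu$ is nonconstant on the weights of every fundamental representation. The bound on Hodge types then shows that these factors act with highest weights of size $O(k)$. This proves the first assertion.

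Let $\fg'$ be the direct sum of the factors in the list, and $\Theta'$ the sum of their sections $\Theta_\fa$. Since $\fg'$ has finite rank, on some smaller disk the sections $D^j\Theta'$ satisfy a relation $\sum a_jD^j\Theta'=0$ with smooth coefficients and $a_J=1$. This proves the second assertion.
\end{proof}

\section{Constancy of the period image}\label{sec:image}

We continue to work over a disk $\Delta$, and we regard $\omega$ also as a Hermitian form on tangent vectors. Let $\cX^+\subseteq f^{-1}(\Delta)$ be the open set where $\omega$ is positive definite along the fibers. Its complement meets each fiber in a proper analytic subset. On $\cX^+$, let $v$ be the lift of $\partial/\partial z$ that is $\omega$-orthogonal to the fibers, and put
\[c=\omega(v,v).\]
For any other lift $v'$ we have $\omega(v',v')=c+\omega(v'-v,v'-v)$. In particular $c$ is bounded over compact subsets of $\Delta$. Our goal is to prove that $c=0$.

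\subsection{Passing to the limit}

When $\omega$ is positive on the fibers, the curvature of $E_k$ is known to be a Toeplitz operator with leading term $kc$ \cite{MaZhang}. We need a weak form of this that allows $\omega$ to degenerate, and we deduce it from Berndtsson's computations \cite{Berndtsson09,Berndtsson11}.

\begin{lem}\label{limit}
Over the smaller disk of Proposition \ref{ode}, we have $\sum_ja_jv^j(c)=0$ on $\cX^+$.
\end{lem}

\begin{proof}
Let $\Pi$ be the orthogonal projection from $L^k$-valued $(n,0)$-forms on a fiber to holomorphic ones. For a bounded function $\psi$, let $T_\psi=\Pi\psi\in\End E_k$. Put $dV=\omega^n/((2\pi)^nn!)$. By the local Morse inequalities \cite{Berman}, $k^{-n}$ times the Bergman density of $E_k$ is bounded, and its upper limit is at most $dV$. Its total mass tends to $\int dV$, by Riemann--Roch and Kawamata--Viehweg vanishing. So
\begin{equation}\label{bergman}
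k^{-n}\tr T_\psi\longrightarrow\int_{X_z}\psi\,dV.
\end{equation}
It suffices to prove, for all $j$ and all $\psi\in C_c^\infty(\cX^+)$, that
\begin{equation}\label{symbol}
k^{-n-1}\int_\Delta\tr\big(D^j\Theta_k\cdot T_\psi\big)\longrightarrow\int_\Delta\int_{X_z}v^j(c)\,\psi\,dV.
\end{equation}

We work over a compact disk containing the image of the support of $\psi$. Fix a smooth lift $v_0$ of $\partial/\partial z$ and a K\"ahler metric on $\cX$. Let $\chi\in C_c^\infty(\cX^+)$ take values in $[0,1]$ and equal $1$ on the support of $\psi$. Then $v'=\chi v+(1-\chi)v_0$ is a smooth lift, and
\[\omega(v'-v,v'-v)\leq C(1-\chi)^2.\]
Here and below $C$ is independent of $k$ and $\chi$, while $C_\chi$ may depend on $\chi$.

Let $\alpha$ be a local holomorphic section of $E_k$. On a fiber, its Lie derivative along $v'$ is $\alpha'+\eta$, where $\alpha'$ has type $(n,0)$ and $\eta$ is, up to sign, the contraction of $\alpha$ with $\bar\partial v'$. Its Lie derivative along $\overline{v'}$ vanishes. Differentiating $\|\alpha\|^2$ twice, as in \cite{Berndtsson09,Berndtsson11}, gives $D\alpha=\Pi\alpha'$ and
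\begin{equation}\label{berndtsson}
\langle\Theta_k\alpha,\alpha\rangle=k\int\omega(v',v')|\alpha|^2-\|(1-\Pi)\alpha'\|^2+O(\|\eta\|^2).
\end{equation}
Also, on the fiber, $\bar\partial\alpha'=-\partial\eta+k\sigma\wedge\alpha$, where $\sigma$ is a constant multiple of the contraction of $\omega$ with $v'$. Thus $|\sigma|_\omega\leq C(1-\chi)$.

We use the following form of H\"ormander's estimate. If an $(n,0)$-form $\phi$ satisfies $\bar\partial\phi=\partial\eta_0+\sigma_0\wedge\alpha$, then
\[\|(1-\Pi)\phi\|\leq\|\eta_0\|+k^{-1/2}\Big(\int|\sigma_0|_\omega^2|\alpha|^2\Big)^{1/2}.\]
To see this, write $(1-\Pi)\phi=\bar\partial^*\gamma$ with $\bar\partial\gamma=0$. Its squared norm equals $\langle\bar\partial\phi,\gamma\rangle$. By the Bochner--Kodaira identity it also equals $\|\partial^*\gamma\|^2+k\langle[\omega,\Lambda]\gamma,\gamma\rangle$, and the estimate follows from Cauchy--Schwarz. For sections $\alpha,\beta$ of $E_k$, we obtain
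\begin{equation}\label{hormander}
\begin{aligned}
\|(1-\Pi)\alpha'\|&\leq C_\chi\|\alpha\|+Ck^{1/2}\|(1-\chi)\alpha\|,\\
\|(1-\Pi)\bar\psi\beta\|&\leq Ck^{-1/2}\|\beta\|.
\end{aligned}
\end{equation}

By \eqref{berndtsson} and \eqref{hormander}, the Hermitian operators $\pm(k^{-1}\Theta_k-T_c)$ are at most $CT_{(1-\chi)^2}+C_\chi/k$. Next, differentiating $\int\psi\,\alpha\wedge\bar\beta$ gives
\[\langle(DT_\psi-T_{v(\psi)})\alpha,\beta\rangle=\langle(1-\Pi)\alpha',(1-\Pi)\bar\psi\beta\rangle,\]
and hence
\[\|(DT_\psi-T_{v(\psi)})\alpha\|\leq C\|(1-\chi)\alpha\|+C_\chi k^{-1/2}\|\alpha\|.\]
Use \eqref{bergman}, letting first $k\to\infty$ and then $\chi\to1$. We find that the trace norms of $k^{-1}\Theta_k-T_c$ and of $DT_\psi-T_{v(\psi)}$, integrated over the disk, are $o(k^n)$.

The second line of \eqref{hormander}, applied to $\bar\psi$, shows that $\|T_cT_\psi-T_{c\psi}\|\to0$. This proves \eqref{symbol} for $j=0$. For the inductive step, integrate by parts on $\Delta$. Since $k^{-1}D^j\Theta_k$ is bounded,
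\[\int_\Delta\tr\big(D^{j+1}\Theta_k\cdot T_\psi\big)=-\int_\Delta\tr\big(D^j\Theta_k\cdot T_{v(\psi)}\big)+o(k^{n+1}).\]
The form $\omega$ is closed, and its contraction with $v$ vanishes on the fibers. So $v$ preserves $dV$, and the same integration by parts holds on the right side of \eqref{symbol}.
\end{proof}

\subsection{Linear independence}

The next lemma is the reason for building $\VV$ from the monodromy of the fibers.

\begin{lem}\label{independence}
Suppose $c(x_0)\ne0$ at a point $x_0\in\cX^+$, and let $X$ be the fiber through $x_0$. Then the functions $v^j(c)$, for $j\geq0$, are linearly independent on $X\cap\cX^+$.
\end{lem}

\begin{proof}
Suppose $\sum_{j\leq J}a_jv^j(c)=0$ on $X\cap\cX^+$, with $a_j\in\C$ and $a_J\neq0$. Choose coordinates $w=(w_0,\dots,w_n)$ centered at $x_0$, with $w_0=z$ and $v=\partial/\partial w_0$ at $x_0$. Trivialize $\VV$ near $x_0$, and grade it by the Hodge decomposition at $x_0$, giving degree $0$ to the top piece, degree $1$ to the next, and so on. Let $Q$ be the flat Hermitian polarization.

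Let $\Omega(w)$ be the holomorphic generator of $L$ whose component of degree $0$ is a fixed vector $\Omega_0$ with $Q(\Omega_0,\Omega_0)=1$. The Higgs field of $\fh$ acts by derivations, so at $x_0$ it is given by commuting elements $\theta_0,\dots,\theta_n\in\fh_\C$. By Griffiths transversality, the component of $\Omega(w)$ of degree $i$ is
\begin{equation}\label{leading}
\frac1{i!}\Big(\sum w_b\theta_b\Big)^i\Omega_0+O(|w|^{i+1}).
\end{equation}
By our choice of coordinates, $Q(\theta_0\Omega_0,\theta_b\Omega_0)$ is $-c(x_0)$ for $b=0$ and is zero for $b\geq1$.

For $g\in GL(\VV_{x_0,\C})$ put
\[u_b^g(w)=\frac{Q(g\Omega(w),\theta_b\Omega_0)}{Q(g\Omega(w),\Omega_0)}.\]
Let $v_g$ be the holomorphic lift of $\partial/\partial z$ that kills $u_1^g,\dots,u_n^g$, and set
\[r_j(g)=-v_g^{\,j+1}(u_0^g)\big|_{w=0}.\]
This is a rational function of $g$, regular at the identity.

We claim that $\sum a_jr_j$ vanishes on the identity component of the algebraic monodromy group of $\VV|_X$. The coefficients of $\omega$ are $-\partial_a\bar\partial_b\log Q(\Omega,\Omega)$. So the functions $v^j(c)$ are rational expressions in the derivatives of $Q(\Omega(x),\Omega(y))$, restricted to the diagonal $x=y$. These expressions do not depend on the generator of $L$ or the fiber coordinates. They therefore define meromorphic functions on the product of the universal cover of $X$ with its conjugate. Our relation holds on an open part of the diagonal, so it holds identically. The value of the $j$-th function at $(\gamma x_0,x_0)$ is $r_j$ of the monodromy of $\gamma$, whenever this is defined. The claim follows by Zariski density.

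By the graded Jacobson--Morozov theorem, there is an $\mathfrak{sl}_2$-triple $(e,h,\theta_0)$ in $\fh_\C$ in which $e$ lowers degrees by one. The vector $\Omega_0$ is a highest weight vector for it, of some weight $l$. The claim applies to $g=\exp(se)$ for $s\in\C$.

Let $\delta_s$ act by $s^i$ in degree $i$, so that $\exp(se)=\delta_s^{-1}\exp(e)\delta_s$. By \eqref{leading}, as $s\to\infty$ we have $\delta_s\Omega(w/s)\to\exp(\sum w_b\theta_b)\Omega_0$. Hence, uniformly for $w$ near $0$,
\[s\,u_b^{\exp(se)}(w/s)\longrightarrow U_b(w)=\frac{Q\big(\exp(e)\exp(\sum w_a\theta_a)\Omega_0,\theta_b\Omega_0\big)}{Q\big(\exp(e)\exp(\sum w_a\theta_a)\Omega_0,\Omega_0\big)}.\]
The Jacobian of $(U_1,\dots,U_n)$ with respect to $(w_1,\dots,w_n)$ at the origin is invertible, since $x_0\in\cX^+$. A computation in $SL_2$ gives
\[\exp(e)\exp(z\theta_0)\Omega_0=(1+z)^l\exp\Big(\frac z{1+z}\theta_0\Big)\Omega_0.\]
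So on the $z$-axis, $U_1=\dots=U_n=0$ and $U_0=-c(x_0)z/(1+z)$. The lift of $\partial/\partial z$ that kills $U_1,\dots,U_n$ is therefore tangent to this axis, and
\[s^{-j}r_j(\exp(se))\longrightarrow(-1)^j(j+1)!\,c(x_0)\ne0.\]
This contradicts $\sum a_jr_j(\exp(se))=0$.
\end{proof}

\begin{cor}\label{image}
After replacing $L$ and $\VV$ by a tensor power, there are a normal projective variety $M$ of dimension $n$ and a morphism $\Phi\colon\cX\to M$, surjective on every fiber, such that $L$ and its metric are pulled back from an ample line bundle on $M$.
\end{cor}

\begin{proof}
By Lemmas \ref{limit} and \ref{independence}, $c$ vanishes over an open subset of every disk $\Delta$, and hence everywhere by analyticity. So at a general point of $\cX$ every tangent vector of $Z$ has a lift killed by the period map of $\fh$. This period map therefore has rank $n$. By \cite[Theorem 1.1]{BBT}, it factors through a dominant algebraic map onto a quasi-projective variety, embedded in the quotient of the period domain, on which a power of $L$ descends to an ample bundle. Let $M$ be the normalization of this variety. Each $X_z$ has closed image of dimension $n$ in $M$, so it surjects onto $M$.
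\end{proof}

Proposition \ref{ode} remains valid after this replacement, with the same proof.

\section{Constancy of the branch divisor}\label{sec:branch}

\begin{prop}\label{branch}
The fibers $X_z$, for $z$ in a dense Zariski open subset of $Z$, are birational to one another.
\end{prop}

\begin{proof}
Consider the generically finite map $\Psi=(\Phi,f)\colon\cX\to M\times Z$, and the finite part of its Stein factorization. Suppose that no component of its branch divisor dominates both $M$ and $Z$. By purity, it is then \'etale over a product $M^\circ\times Z^\circ$ of dense open sets. Its fibers are isomorphic covers of $M^\circ$, and we are done.

So suppose that some component dominates both. Restrict to a general disk $\Delta$ in $Z$. Near a general point of a ramification divisor above this component, there are coordinates $(z,t,x_2,\dots,x_n)$ on $\cX$ and $(u,x_2,\dots,x_n)$ on an open set $O\subseteq M$ in which $\Phi$ is given by
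\[u=z+t^e,\qquad e\geq2.\]
We may assume that $\Psi$ is finite over the points of $O\times\Delta$ where $u=z$, and that the metric of $L$ is smooth with positive curvature on $O$.

For large $b$ there is a section $s$ of $L^b$ on $M$ whose norm attains its maximum only inside $O$. To obtain one, take a H\"ormander peak section of the canonical bundle twisted by a high power of $L$, on a resolution of $M$. Then multiply it by a fixed section of the anticanonical bundle twisted by a power of $L$. After a small generic perturbation, the maximum of $|s|$ is unique and nondegenerate. Translate the coordinates so that it occurs at the origin $o$ of $O$, and normalize $|s(o)|=1$. Then $\log|s|^2=-q$ up to terms of order three, for a positive definite real quadratic form $q$. Let $x_0\in\cX$ be the origin.

Since $c=0$, the field $v$ is the meromorphic lift of $\partial/\partial z$ tangent to the fibers of $\Phi$. Near $x_0$,
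\[v=\frac\partial{\partial z}-\frac1{et^{e-1}}\frac\partial{\partial t}.\]
Let $P$ be its divisor of poles. For large $a$, after shrinking $\Delta$, Serre vanishing on $M\times\Delta$ gives a section $\alpha_0$ of $K_{\cX/\Delta}(-P)\otimes L^a$ with prescribed jets on the finite set $\Psi^{-1}(o,0)$. We require it to agree to high order with $t^e\,dt\wedge dx_2\wedge\dots\wedge dx_n$ at $x_0$, in a trivialization of $L$ on $O$, and to vanish to high order at the other points.

For $k=a+bl$, put $\alpha=s^l\alpha_0$, a holomorphic section of $E_k$. The contraction of $dz\wedge\alpha$ with $v$ is a holomorphic $n$-form on the total space lifting $\alpha$. The Higgs field of $\VV$ kills $v$, so the covariant exterior derivative of this form is $dz\wedge\beta$, where $\beta=s^l\beta_0$ is again a holomorphic section of $E_k$. Here $\beta_0$ is the Lie derivative of $\alpha_0$ along $v$, and the local formula shows that $\beta_0(x_0)\ne0$.

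Thus the Gauss--Manin derivative of $\alpha$ is $\beta$. It follows that $\theta\alpha=0$ and $D\alpha=\beta$. Differentiating $\Theta_k\alpha=0$ gives $\Theta_k\beta=-(D\Theta_k)\alpha$. So Proposition \ref{ode} yields
\begin{equation}\label{subharmonic}
\partial_z\partial_{\bar z}\log\|\beta\|^2\geq-\frac{\langle\Theta_k\beta,\beta\rangle}{\|\beta\|^2}\geq-Ck\,\frac{\|\alpha\|}{\|\beta\|}.
\end{equation}

Put $z=\zeta/\sqrt l$, and evaluate the norms by Laplace's method. Away from $\Psi^{-1}(o,0)$ the integrands are exponentially small. The points of this set other than $x_0$ contribute at most a large negative power of $l$. Near $x_0$, change variables from $t$ to $u$ and rescale by $\sqrt l$. We find, locally uniformly in $\zeta\in\C$, that
\[l^{\,n-1+1/e}\,\|\beta\|^2\longrightarrow I(\zeta)=C_0\int_{\C^n}\exp(-q(u,x))\,|u-\zeta|^{2/e-2}\]
for a constant $C_0>0$. Since $\alpha_0(x_0)=0$, we also have $\|\alpha\|/\|\beta\|\to0$.

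By \eqref{subharmonic}, $\log I$ is subharmonic on $\C$. But $I$ is positive and tends to zero at infinity, because $e\geq2$. This contradicts the maximum principle.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

\begin{thm}\label{main}
Let $B$ be a quasi-projective scheme over $\OS$, and let $\cY\to\cX\to B$ be smooth projective morphisms, the second with geometrically connected fibers. Consider the points $b\in B(\OS)$ for which the generic fiber $Y_b\to X_b$ has generically finite period map.

The varieties $X_b$ lie in finitely many birational classes over $\overline K$. If $K_{\cX/B}$ is relatively ample, they lie in finitely many isomorphism classes over $K$.
\end{thm}

\begin{proof}
We may assume that the fibers of $\cX$ have positive dimension. Enlarge $S$ so that $\OS$ is finite \'etale over some $\Z[1/m]$.

Suppose that there is an infinite set of points $b$ whose varieties $X_b$ are pairwise not birational. Regard it as a set of integral points of the Weil restriction of $B$ to $\Z[1/m]$. Choose a positive-dimensional component of its Zariski closure over $\Q$, and a resolution of singularities $Z$ of this component. Since $Z$ has dense rational points, it is geometrically connected. After enlarging $m$, it has a smooth model that is proper over the Weil restriction, and a dense set of our points lifts to $Z(\Z[1/m])$.

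Pull $\cY$ and $\cX$ back to $Z\otimes\OS$, and regard them as schemes over $Z$. This gives morphisms as in \eqref{tower}. The component of $\cX_\C$ corresponding to the inclusion $K\subseteq\C$ satisfies the standing assumptions of Section \ref{sec:curv}. By Proposition \ref{branch}, infinitely many of the $X_b$ are birational over $\C$, and hence over $\overline K$. This is a contradiction.

Now suppose that $K_{\cX/B}$ is relatively ample. Birational varieties with ample canonical bundle are isomorphic, so there are finitely many isomorphism classes over $\overline K$. The scheme of isomorphisms between fibers of $\cX$ is finite and unramified over $B\times B$ in characteristic zero. It is therefore finite and unramified everywhere after we enlarge $S$. So two of the $X_b$ that are isomorphic over $\overline K$ become isomorphic over an extension of bounded degree, unramified outside $S$. By Hermite--Minkowski, they become isomorphic over one fixed finite Galois extension of $K$. A variety with finite automorphism group has only finitely many twists split by a given finite extension, which completes the proof.
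\end{proof}

Theorem \ref{intro-main} follows by taking for $B$ the open subscheme of the relative Hilbert scheme that parametrizes families with the given Hilbert polynomials. For its second assertion, we restrict further to the open subscheme where the canonical bundle of the base is ample.

\end{document}
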